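\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remarks}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\hH}{\mathrm{H}^2}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The sharp Chang--Marshall inequality]{Level sets and the sharp Chang--Marshall inequality on the Dirichlet space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the best constant in the Chang--Marshall inequality is $e$, as conjectured by Andreev and Matheson. The inequality is extended to orthonormal systems in the Dirichlet space, and all cases of equality are found. We also obtain a stability estimate and show that its exponent is optimal.
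\end{abstract}

\maketitle

\section{Introduction}

This note is about the best constant in the Chang--Marshall inequality. Background on the Dirichlet space is given in \cite{EKMR}. For the inequality and the associated extremal problem we refer to \cite{AM,CM,CiM,E,Ma,MP}.

Write $\DD$ for the open unit disc, $\TT$ for the unit circle, and $dA$ and $dm$ for area measure on $\DD$ and arclength on $\TT$, both normalized to have mass one. The Dirichlet integral of a holomorphic function $f$ on $\DD$ is
$$
\cD(f):=\int_\DD|f'(z)|^2\,dA(z)=\sum_{n\geq1}n\,|\widehat f(n)|^2 .
$$
We work in the Hilbert space $\cD_0$ of those $f$ for which $f(0)=0$ and $\cD(f)<\infty$, with the norm $\|f\|:=\cD(f)^{1/2}$. The monomials $z^n/\sqrt n$, $n\geq1$, form an orthonormal basis. The space $\cD_0$ embeds compactly in the Hardy space $\hH$, and we identify its elements with their boundary values.

For $s>0$, consider the level set
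$$
E_f(s)=\{\zeta\in\TT : |f(\zeta)|\geq s\}.
$$
Beurling \cite{B} proved that $m(E_f(s))\leq e^{1-s^2}$ when $\|f\|\leq1$. Hence the integral of $e^{\alpha|f|^2}$ is bounded on the unit ball of $\cD_0$ for each $\alpha<1$. Answering a question of Moser, Chang and Marshall \cite{CM} showed that this remains true for $\alpha=1$, which is the largest possible exponent. In 1994, Andreev and Matheson \cite{AM} conjectured that the identity function is extremal, that is,
\begin{equation}\label{conj}
\int_\TT e^{|f|^2}\,dm\leq e,\qquad f\in\cD_0,\quad \|f\|\leq1 .
\end{equation}
To our knowledge the conjecture has remained open. We prove it here. More generally, we show that
$$
\int_\TT e^{|f_1|^2+\dots+|f_N|^2}\,dm\leq e^{1+\frac12+\dots+\frac1N}
$$
for every orthonormal system $f_1,\dots,f_N$ in $\cD_0$ (Theorem \ref{main}). We also show that the deficit in \eqref{conj} controls the sixth power of the distance to the extremal functions, and no lower power (Theorem \ref{stab}). The theorems of Beurling and of Chang and Marshall are not used in the proofs.

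Our argument has a parallel in the work of El-Fallah, Kellay, Shabankhah and Youssfi \cite{EKSY}. They control the level sets of a symbol through the Hilbert--Schmidt norm of its composition operator, which is both a series in the powers of the symbol and an explicit integral. We consider a composition operator induced by a diffeomorphism of the circle, built from $f$. Its Hilbert--Schmidt norm is infinite. However, its squared singular values dominate the harmonic series term by term, and the sum of the differences is again an explicit integral.

\section{A trace formula}

By a \emph{smooth density} we mean a strictly positive function $\rho\in C^\infty(\TT)$ with $\int_\TT\rho\,dm=1$. Its entropy is
$$
\Ent(\rho):=\int_\TT\rho\log\rho\,dm .
$$
The inner product and the norm of $L^2(\rho):=L^2(\TT,\rho\,dm)$ carry the subscript $\rho$. Set
\begin{equation}\label{phi}
\sigma(\theta)=\int_0^\theta\rho(e^{i\tau})\,d\tau,\qquad \varphi(e^{i\theta})=e^{i\sigma(\theta)}.
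\end{equation}
Then $\varphi$ is a diffeomorphism of $\TT$ which carries $\rho\,dm$ to $dm$. Therefore its powers $\varphi^k=e^{ik\sigma}$, $k\in\ZZ$, form an orthonormal basis of $L^2(\rho)$.

Let $J:\cD_0\to L^2(\rho)$ be the inclusion, which is compact and injective. Up to a unitary change of variable, it is the composition operator from $\cD_0$ to $L^2(m)$ induced by the inverse map of $\varphi$. Using the monomial basis of $\cD_0$, we see that $K:=JJ^*$ is given by
\begin{equation}\label{K}
Kg=\sum_{j\geq1}\frac1j\,\langle g,z^j\rangle_\rho\,z^j,\qquad g\in L^2(\rho).
\end{equation}

If $A$ is a positive compact operator of infinite rank, we write $\lambda_1(A)\geq\lambda_2(A)\geq\cdots$ for its nonzero eigenvalues, repeated according to multiplicity. Ky Fan's inequality states that
\begin{equation}\label{fan}
\sum_{n=1}^N\langle Ae_n,e_n\rangle\leq\sum_{n=1}^N\lambda_n(A)
\end{equation}
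for all orthonormal vectors $e_1,\dots,e_N$. We put
$$
\beta_n=\beta_n(\rho):=\lambda_n(K)=\lambda_n(J^*J).
$$
For $\rho=1$ we have $\beta_n=1/n$. The first lemma shows that these values are the smallest possible. The use of the powers of $\varphi$ as test functions goes back to the work of Hersch, Payne and Schiffer \cite{HPS} on Steklov eigenvalues.

\begin{lem}\label{lower}
For every smooth density $\rho$ and every $n\geq1$,
$$
\beta_n\geq\frac1n+\frac1{2n^2}\,\inf_{h\in\cD_0}\|\varphi^n-h\|_\rho^2 .
$$
\end{lem}

\begin{proof}
Choose a unit vector $g=\sum_{k=1}^nb_k\varphi^k$ in $L^2(\rho)$ which is orthogonal to the first $n-1$ eigenvectors of $K$, and let
$$
G=\sum_{k=1}^n\frac{b_k}{k}\,\varphi^k .
$$
Since $\sigma'=\rho$, we have $-i\,dG/d\theta=g\rho$. Thus $\langle g,z^j\rangle_\rho=j\widehat G(j)$ for all $j\in\ZZ$. By \eqref{K} and Parseval's identity,
\begin{align*}
\langle Kg,g\rangle_\rho=\sum_{j\geq1}j\,|\widehat G(j)|^2
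&\geq\sum_{j\in\ZZ}j\,|\widehat G(j)|^2=\int_\TT g\,\overline G\,\rho\,dm\\
&=\sum_{k=1}^n\frac{|b_k|^2}{k}\geq\frac1n+\frac{1-|b_n|^2}{n^2}.
\end{align*}
Let $Q$ be the orthogonal projection of $L^2(\rho)$ onto $\ker K=(J\cD_0)^\perp$. By the choice of $g$,
$$
\langle Kg,g\rangle_\rho\leq\beta_n\big(1-\|Qg\|_\rho^2\big).
$$
Comparing the two estimates, we get first $\beta_n\geq1/n$, and then
$$
\beta_n-\frac1n\geq\frac{1-|b_n|^2}{n^2}+\frac{\|Qg\|_\rho^2}{n}.
$$
Finally, $\|\varphi^n-\overline{b_n}\,g\|_\rho^2=1-|b_n|^2$, so that
$$
\inf_{h\in\cD_0}\|\varphi^n-h\|_\rho^2=\|Q\varphi^n\|_\rho^2
\leq2\big(1-|b_n|^2+\|Qg\|_\rho^2\big)\leq2n^2\Big(\beta_n-\frac1n\Big).\qedhere
$$
\end{proof}

The next lemma is a standard fact of perturbation theory. We include its proof because neither operator is assumed to have a finite trace.

\begin{lem}\label{pert}
Let $A$ and $B$ be positive compact operators of infinite rank on a separable Hilbert space. If $R=B-A$ is of trace class, then
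$$
\lim_{N\to\infty}\sum_{n=1}^N\big(\lambda_n(B)-\lambda_n(A)\big)=\tr R .
$$
\end{lem}

\begin{proof}
Let $(e_n)$ be orthonormal vectors with $Be_n=\lambda_n(B)e_n$, and let $(e_j')$ be an orthonormal basis of $\ker B$, possibly finite or empty. Together they form an orthonormal basis of the space. Applying \eqref{fan} to $A=B-R$ and to the vectors $e_1,\dots,e_N,e_1',\dots,e_M'$, we obtain
$$
\sum_{n=1}^N\big(\lambda_n(B)-\lambda_n(A)\big)
\leq\sum_{n=1}^N\langle Re_n,e_n\rangle+\sum_{j=1}^M\langle Re_j',e_j'\rangle+M\lambda_{N+1}(A).
$$
Let $N\to\infty$, and then let $M$ increase to $\dim\ker B$. It follows that the upper limit of the left side is at most $\tr R$. Exchanging $A$ and $B$ shows that the lower limit is at least $\tr R$.
\end{proof}

Morpurgo \cite{Mo} found that the entropy enters the conformal variation of regularized traces on spheres. The following theorem is a formula of the same kind. For our purpose, the essential point is that its terms all have the same sign.

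\begin{thm}\label{trace}
For every smooth density $\rho$,
$$
\sum_{n\geq1}\Big(\beta_n(\rho)-\frac1n\Big)=\Ent(\rho),
$$
and every term of the series is nonnegative.
\end{thm}

\begin{proof}
The last assertion is contained in Lemma \ref{lower}. We compare $K$ with the operator
$$
Ag=\sum_{j\geq1}\frac1j\,\langle g,\varphi^j\rangle_\rho\,\varphi^j,\qquad g\in L^2(\rho),
$$
for which $\lambda_n(A)=1/n$. For $0<|x|<2\pi$, let
$$
L(x):=\sum_{j\geq1}\frac{e^{ijx}}{j}=-\log\Big|2\sin\frac x2\Big|+\frac i2\big(\pi\operatorname{sgn}x-x\big).
$$
The series also converges in $L^2$. Hence $K$ and $A$ are integral operators with respect to $\rho\,dm$, and their kernels at the point $(e^{i\theta},e^{i\tau})$ are $L(x)$ and $L(y)$ respectively, where
$$
x=\theta-\tau,\qquad y=\sigma(\theta)-\sigma(\tau).
$$
If $0<|x|<2\pi$, then $0<|y|<2\pi$ and $y$ has the sign of $x$. The kernel of $R=K-A$ is therefore
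$$
R(e^{i\theta},e^{i\tau})=\log\frac{\sin(y/2)}{\sin(x/2)}+\frac i2\,(y-x).
$$
The quotient $y/x=\int_0^1\sigma'(\tau+sx)\,ds$ is smooth and positive, also at $x=0$. Consequently this kernel extends to a $C^\infty$ function on $\TT^2$, and
$$
R(\zeta,\zeta)=\log\rho(\zeta),\qquad\zeta\in\TT.
$$
After the change of variable $\varphi$ in each argument, the kernel is still smooth, and its double Fourier coefficients are the matrix entries of $R$ in the basis $(\varphi^k)$. These entries are thus absolutely summable. So $R$ is of trace class and
$$
\tr R=\int_\TT R(\zeta,\zeta)\,\rho(\zeta)\,dm(\zeta)=\Ent(\rho).
$$
It remains to apply Lemma \ref{pert}.
\end{proof}

Keeping only the first term of the series, we obtain a bound for $\|J\|^2=\beta_1$.

\begin{cor}\label{entropy}
For every smooth density $\rho$ and every $f\in\cD_0$,
$$
\int_\TT|f|^2\rho\,dm\leq\big(1+\Ent(\rho)\big)\,\cD(f).
$$
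\end{cor}

\begin{rem}
1. Neither constant in Corollary \ref{entropy} can be lowered. Equality holds for $\rho=1$ and $f=z$. If $\rho$ is the Poisson kernel at $a\in\DD$ and $f=-\log(1-\overline az)$, then $\Ent(\rho)=\cD(f)=f(a)$, so the left side is at least $|f(a)|^2=\Ent(\rho)\,\cD(f)$. Here $\Ent(\rho)\to\infty$ as $|a|\to1$.

\medskip

2. Let $T_u$ be the Toeplitz operator on $\hH$ with real symbol $u$. Then $-i\,d/d\theta-T_u$ is the Lax operator of the Benjamin--Ono equation. The inequality $\beta_n\geq1/n$ can also be read off, with $u=n\rho$, from the description of its spectrum by G\'erard and Kappeler \cite{GK}. Their trace formulas, whose terms are nonnegative spectral gaps, suggested Theorem \ref{trace}.
\end{rem}

\section{Exponential integrability}

A second proof of the Chang--Marshall inequality was given by Marshall \cite{Ma}, and Ess\'en \cite{E} extended the inequality to functions whose image has area at most $\pi$. These arguments do not identify the best constant. Andreev and Matheson \cite{AM} proved that the integral of $e^{\alpha|f|^2}$ attains its maximum on the unit ball when $\alpha<1$, and that the identity is a local maximum in a restricted sense. Weak continuity of the functional and properties of extremal functions were studied in \cite{CiM,MP}.

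For a polynomial $f$, inequality \eqref{conj} is already contained in Corollary \ref{entropy}. Indeed, if $Z=\int_\TT e^{|f|^2}dm$ and $\rho=e^{|f|^2}/Z$, then
$$
\log Z=\int_\TT|f|^2\rho\,dm-\Ent(\rho)\leq1 .
$$
The remaining terms of the trace formula give more. To treat the cases of equality we need the following lemma.

\begin{lem}\label{rigid}
Let $n\geq1$ and $c>0$. Let $(\rho_k)$ be smooth densities such that $\rho_k\geq c$ and
$$
\beta_n(\rho_k)\to\frac1n,\qquad\beta_{n+1}(\rho_k)\to\frac1{n+1}.
$$
Then $\int_I\rho_k\,dm\to m(I)$ for every arc $I\subset\TT$.
\end{lem}

\begin{proof}
Define $\sigma_k$ and $\varphi_k$ from $\rho_k$ by \eqref{phi}. We must show that $\sigma_k(\theta)\to\theta$ on $[0,2\pi]$. By Helly's selection theorem, it is enough to identify the limit $\sigma$ of a pointwise convergent subsequence. This limit is nondecreasing, with $\sigma(0)=0$ and $\sigma(2\pi)=2\pi$.

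By Lemma \ref{lower} and the bound $\rho_k\geq c$, the distances in $L^2(m)$ from $\varphi_k^n$ and $\varphi_k^{n+1}$ to $\cD_0$ tend to zero. By dominated convergence, $e^{in\sigma}$ and $e^{i(n+1)\sigma}$ are then the boundary values of inner functions $u$ and $v$ vanishing at the origin. Since $u^{n+1}=v^n$, the order of the zero of $u$ at the origin is a multiple of $n$. Hence it is at least $n$.

By a theorem of F.~and M.~Riesz, a function in $\mathrm H^1$ whose boundary values agree a.e.\ with a function of bounded variation is continuous on $\overline\DD$ (see \cite[Chapter 3]{D}). Thus $u$ is a finite Blaschke product. Write $u(e^{i\theta})=e^{i\chi(\theta)}$ with $\chi$ smooth. The derivative $\chi'$ is the sum of the Poisson kernels at the zeros of $u$, so $\chi'\geq n$. Since $n\sigma-\chi\in2\pi\ZZ$ a.e., we have $n\sigma'=\chi'$ wherever $\sigma$ is differentiable. So $\sigma'\geq1$ a.e. As $\sigma$ is nondecreasing, this gives $\sigma(\theta)\geq\theta$ and $2\pi-\sigma(\theta)\geq2\pi-\theta$. Therefore $\sigma(\theta)=\theta$.
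\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $f_1,\dots,f_N$ be orthonormal in $\cD_0$, let $1\geq\alpha_1\geq\dots\geq\alpha_N>0$, and put $\alpha_n=0$ for $n>N$. Then
\begin{equation}\label{ineq}
\int_\TT\exp\Big(\sum_{n=1}^N\alpha_n|f_n|^2\Big)\,dm\leq\exp\Big(\sum_{n=1}^N\frac{\alpha_n}{n}\Big).
\end{equation}
Equality holds if and only if
\begin{equation}\label{span}
\operatorname{span}(f_1,\dots,f_l)=\operatorname{span}(z,\dots,z^l)\quad\text{whenever }\alpha_l>\alpha_{l+1}.
\end{equation}
\end{thm}

\begin{proof}
Put $Z=\int_\TT e^W dm$, where
\begin{equation}\label{W}
W=\sum_{n=1}^N\alpha_n|f_n|^2=\sum_{l=1}^N(\alpha_l-\alpha_{l+1})\sum_{n=1}^l|f_n|^2 .
\end{equation}
Suppose first that the $f_n$ are polynomials. Then $\rho=e^W/Z$ is a smooth density. By \eqref{W} and by \eqref{fan} applied to $J^*J$,
$$
\log Z+\Ent(\rho)=\int_\TT W\rho\,dm\leq\sum_{n=1}^N\alpha_n\beta_n(\rho).
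$$
Theorem \ref{trace} now gives
\begin{equation}\label{rest}
\log Z+\sum_{n\geq1}(1-\alpha_n)\Big(\beta_n(\rho)-\frac1n\Big)\leq\sum_{n=1}^N\frac{\alpha_n}{n}.
\end{equation}
The series on the left has nonnegative terms, so \eqref{ineq} holds.

In the general case, apply the Gram--Schmidt process to Taylor polynomials of the $f_n$ and pass to a subsequence. We obtain orthonormal systems of polynomials which converge to $(f_1,\dots,f_N)$ in norm and a.e.\ on $\TT$. Let $Z_k$ and $\rho_k$ be the corresponding integrals and densities. By Fatou's lemma $Z\leq\liminf Z_k$, which proves \eqref{ineq}.

Assume that equality holds in \eqref{ineq}. Then $Z_k\leq Z$ and $Z_k\to Z$. Hence $\rho_k\geq1/Z$, and \eqref{rest} shows that $\beta_n(\rho_k)\to1/n$ for every $n>N$. Also, $\rho_k\to e^W/Z$ a.e., and so in $L^1(m)$ by Scheff\'e's lemma. It follows from Lemma \ref{rigid} that $W=\log Z$ a.e. Integrating \eqref{W}, we find
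\begin{equation}\label{zero}
\sum_{l=1}^N(\alpha_l-\alpha_{l+1})\sum_{n=1}^l\Big(\int_\TT|f_n|^2\,dm-\frac1n\Big)=0 .
\end{equation}
Fix $l$, and let $p_j$ be the squared norm of the orthogonal projection of $z^j/\sqrt j$ onto $\operatorname{span}(f_1,\dots,f_l)$. Then $0\leq p_j\leq1$ and $\sum_jp_j=l$, so
$$
\sum_{n=1}^l\int_\TT|f_n|^2\,dm=\sum_{j\geq1}\frac{p_j}{j}\leq\sum_{j=1}^l\frac1j,
$$
with equality only when $p_1=\dots=p_l=1$. Thus \eqref{zero} implies \eqref{span}.

Conversely, $\sum_{n\leq l}|f_n|^2$ depends only on the span of $f_1,\dots,f_l$. So \eqref{span} and \eqref{W} give $W=\sum_n\alpha_n/n$ on $\TT$, and equality holds.
\end{proof}

The case $N=1$ of the next corollary is the conjecture of Andreev and Matheson. Applied to $\sqrt\alpha f$, it also solves their extremal problem for every $0<\alpha<1$.

\begin{cor}\label{AM}
Let $f\in\cD_0$ satisfy $\cD(f)\leq1$ and vanish to order at least $N\geq1$ at the origin. Then
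$$
\int_\TT e^{|f|^2}\,dm\leq e^{\cD(f)/N},
$$
with equality if and only if $f$ is a constant multiple of $z^N$.
\end{cor}

\begin{proof}
We may assume that $f\neq0$. Apply Theorem \ref{main} with $f_n=z^n/\sqrt n$ and $\alpha_n=1$ for $n<N$, and with $f_N=f/\|f\|$ and $\alpha_N=\cD(f)$.
\end{proof}

\begin{rem}
1. In terms of level sets, \eqref{conj} reads
$$
\int_0^\infty m(E_f(s))\,e^{s^2}\,2s\,ds\leq e-1,\qquad\|f\|\leq1 .
$$
Chebyshev's inequality applied to \eqref{conj} gives Beurling's estimate with its original constant. For a zero of order $N$ at the origin, Corollary \ref{AM} improves that estimate to $m(E_f(s))\leq e^{1/N-s^2}$.

\medskip

2. Theorem \ref{main} has a consequence for the operators studied in \cite{EKSY}. Let $\psi$ be a nonconstant holomorphic self-map of $\DD$ with $\psi(0)=0$. Suppose that $C_\psi f=f\circ\psi$ is compact on $\cD_0$, with singular values $s_1\geq s_2\geq\cdots$. Then
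$$
\int_\TT\frac{dm}{(1-|\psi|^2)^p}\leq\exp\Big(p\sum_{n\geq1}\frac{s_n^2}{n}\Big),\qquad0<p\leq s_1^{-2},
$$
and equality holds for $\psi(z)=rz$, $0<r<1$. To see this, let $k_w(z)=-\log(1-\overline wz)$ be the reproducing kernel of $\cD_0$, and let $(f_n)$ be orthonormal with $C_\psi C_\psi^*f_n=s_n^2f_n$. Then
$$
\sum_{n\geq1}s_n^2|f_n(w)|^2=\|C_\psi^*k_w\|^2=\log\frac1{1-|\psi(w)|^2},\qquad w\in\DD.
$$
Each $|f_n|^2$ is at most the Poisson integral of its boundary values. So, by Jensen's inequality, \eqref{ineq} remains true with $f_n(r\zeta)$, $r<1$, in place of $f_n(\zeta)$. Take $\alpha_n=ps_n^2$, let $N\to\infty$, and then let $r\to1$ using Fatou's lemma.

\medskip

3. The Dirichlet integral counts area with multiplicity. We do not determine the best constant in Ess\'en's version \cite{E}, where multiplicity is ignored.
\end{rem}

Our last theorem measures how far a function can be from the extremals when \eqref{conj} is almost an equality. For $\|f\|=1$, set
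$$
d(f):=\min_{|\lambda|=1}\|f-\lambda z\|=\big(2-2|f'(0)|\big)^{1/2}.
$$
The proof follows the scheme of Bianchi and Egnell \cite{BE}, which combines a local expansion with a compactness argument. The exponent $2$ is the usual one in such estimates, and Frank \cite{F} found Sobolev inequalities for which it is $4$. Here there is a curve along which the terms of order two and four both vanish.

\begin{thm}\label{stab}
There is a constant $c>0$ such that
\begin{equation}\label{six}
\int_\TT e^{|f|^2}\,dm\leq e-c\,d(f)^6,\qquad f\in\cD_0,\quad\|f\|=1 .
\end{equation}
The exponent $6$ cannot be replaced by a smaller one.
\end{thm}

\begin{proof}
\emph{Step 1: expansion near the identity.} Let $X$ be the space of $g\in\cD_0$ with $g'(0)=0$, regarded as a real Hilbert space. If $d(f)$ is small, then, up to a unimodular factor,
$$
f=\frac{z+g}{\sqrt{1+\|g\|^2}},\qquad g\in X,\quad\|g\|\asymp d(f).
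$$
Put $\Psi(g)=\log\int_\TT e^{|f|^2}dm$.

The function $\Psi$ is real-analytic near $0$. Indeed, for $h\in\cD_0$, expand $e^{|z+h|^2}=\exp(1+2\Re(\overline zh)+|h|^2)$ on $\TT$ in terms homogeneous in $h$. The sum of their absolute values is at most $e^{(1+|h|)^2}\leq e^{2+2|h|^2}$. By \eqref{conj}, this has integral at most $e^3$ when $\|h\|^2\leq1/2$. So the integral of the term of degree $k$ is bounded by $e^3(\sqrt2\|h\|)^k$, and analyticity follows. Expanding to second order, we get
\begin{equation}\label{hess}
\Psi(g)=1-\sum_{n\geq2}(n-2)\,|\widehat g(n)|^2+O(\|g\|^3).
\end{equation}

The quadratic form vanishes in the direction $z^2$. To go further, take
$$
g=tz^2+at^2z^3+bt^3z^4
$$
with $t,a,b$ real. Put $x=t^2$ and $s=(1+2x+3a^2x^2+4b^2x^3)^{-1}$. On $\TT$ we have $|f|^2=r_0+2\Re(r_1z+r_2z^2+r_3z^3)$, where
\begin{align*}
r_0&=s(1+x+a^2x^2+b^2x^3),& r_1&=st(1+ax+abx^2),\\
r_2&=st^2(a+bx),& r_3&=sbt^3 .
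\end{align*}
Parseval's identity for $\exp(r_1z+r_2z^2+r_3z^3)$ gives $\Psi(g)=r_0+\log S$, with
$$
S=1+r_1^2+\Big(r_2+\frac{r_1^2}{2}\Big)^2+\Big(r_3+r_1r_2+\frac{r_1^3}{6}\Big)^2+O(x^4).
$$
Up to terms of order $x^3$,
$$
r_0=1-x+(2-2a^2)x^2,\qquad S=1+x+\big(a^2+3a-\tfrac{15}4\big)x^2 .
$$
Hence
\begin{equation}\label{four}
\Psi(g)=1-\big(a-\tfrac32\big)^2t^4+O(t^6).
\end{equation}
For $a=3/2$ we keep one more term:
\begin{align*}
r_0&=1-x-\tfrac52x^2+\big(\tfrac{47}4-3b^2\big)x^3+O(x^4),\\
S&=1+x+3x^2+\big(b^2+\tfrac{31}3b-\tfrac{809}{36}\big)x^3+O(x^4).
\end{align*}
In this case, therefore,
\begin{equation}\label{sixth}
\Psi(g)=1-\Big(\tfrac1{24}+2\big(b-\tfrac{31}{12}\big)^2\Big)t^6+O(t^8).
\end{equation}
Since $d(f)\asymp|t|$, this shows that \eqref{six} fails with any exponent less than $6$.

\medskip

\emph{Step 2: the local estimate.} Let $Y=\{v\in X:\widehat v(2)=0\}$. Every $g\in X$ can be written as $g_t+v$, where $t\in\CC$, $v\in Y$ and
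$$
g_t=tz^2+\tfrac32t^2z^3+\tfrac{31}{12}t^3z^4 .
$$
Denote by $\Gamma(t)\in Y$ the gradient of $v\mapsto\Psi(g_t+v)$ at $v=0$. We claim that $\|\Gamma(t)\|=O(|t|^4)$.

For $|\lambda|=1$, the isometry $g\mapsto\overline\lambda g(\lambda z)$ preserves $\Psi$ and $Y$ and sends $g_t$ to $g_{\lambda t}$. It therefore sends $\Gamma(t)$ to $\Gamma(\lambda t)$. So the coefficient of $t^j\,\overline t^{\,k}$ in the Taylor expansion of $\Gamma$ is a multiple of $z^{j-k+1}$. As it lies in $Y$, it vanishes unless $j-k\geq2$. Thus
$$
\Gamma(t)=\gamma_2t^2z^3+\gamma_3t^3z^4+O(|t|^4).
$$
The numbers $\gamma_2,\gamma_3$ are real, because $\Psi$ is invariant under conjugation of the Taylor coefficients of $g$. Now \eqref{four} and \eqref{sixth} are Taylor expansions of a function analytic in $(t,a,b)$, so they may be differentiated with respect to the parameters. At $a=3/2$, $b=31/12$, differentiating \eqref{four} in $a$ gives $3\gamma_2t^4=O(t^6)$, and differentiating \eqref{sixth} in $b$ gives $4\gamma_3t^6=O(t^7)$. Hence $\gamma_2=\gamma_3=0$, as claimed.

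For $v\in Y$ we have $\sum_n(n-2)|\widehat v(n)|^2\geq\|v\|^2/3$. Also $\Psi(g_t)=\Psi(g_{|t|})$. Using \eqref{hess}, \eqref{sixth} and the continuity of the second derivative of $\Psi$, we obtain, for small $t$ and $v$,
\begin{align*}
\Psi(g_t+v)&\leq\Psi(g_t)+C|t|^4\|v\|-\tfrac14\|v\|^2\\
&\leq1-\tfrac1{24}|t|^6+C'|t|^8-\tfrac18\|v\|^2\\
&\leq1-c'\|g_t+v\|^6,
\end{align*}
with $c'>0$. So \eqref{six} holds when $d(f)$ is sufficiently small.

\medskip

\emph{Step 3: compactness.} By Fatou's lemma, it suffices to prove \eqref{six} for polynomials. Suppose that it fails for every $c>0$. Then there are polynomials $f_k\in\cD_0$ with $\|f_k\|=1$ such that $Z_k=\int_\TT e^{|f_k|^2}dm$ satisfies
$$
0\leq e-Z_k<d(f_k)^6/k .
$$
In particular $Z_k\to e$. We show that $d(f_k)\to0$ along a subsequence, which contradicts Step 2.

Let $\rho_k=e^{|f_k|^2}/Z_k$, so that $\rho_k\geq1/e$. By \eqref{rest}, $\beta_2(\rho_k)\to1/2$ and $\beta_3(\rho_k)\to1/3$. Thus Lemma \ref{rigid} applies to $(\rho_k)$. After passing to a subsequence, $f_k\to f$ weakly in $\cD_0$ and a.e.\ on $\TT$, whence $\rho_k\to e^{|f|^2-1}$ a.e. If $(\rho_k)$ is uniformly integrable on an arc, then this convergence holds in $L^1$ of that arc, and Lemma \ref{rigid} shows that $|f|=1$ a.e.\ there.

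Put $q_\pm=(1\pm z)/2$. By the parallelogram law,
$$
\cD(q_+f_k)+\cD(q_-f_k)=\tfrac12\big(\cD(f_k)+\cD(zf_k)\big)\leq\tfrac32 .
$$
Along a further subsequence, $\cD(qf_k)\leq3/4$ for a fixed $q\in\{q_+,q_-\}$. On the arc $I=\{\zeta\in\TT:|q(\zeta)|^2\geq7/8\}$, inequality \eqref{conj} gives
$$
\int_Ie^{\frac76|f_k|^2}\,dm\leq\int_\TT e^{\frac43|qf_k|^2}\,dm\leq e .
$$
Hence $(\rho_k)$ is uniformly integrable on $I$. So $|f|=1$ a.e.\ on $I$, and in particular $f\neq0$.

We finish with an argument of Lions \cite{L} (see also \cite{CiM}). Let $P$ be a nonzero Taylor polynomial of $f$. Then $\|f_k-P\|^2\to1-\|P\|^2<1$, so there is $\kappa>1$ with $\kappa\|f_k-P\|\leq1$ for large $k$. Since $P$ is bounded, $|f_k|^2\leq\kappa|f_k-P|^2+C$ on $\TT$. By \eqref{conj}, for large $k$,
$$
\int_\TT e^{\kappa|f_k|^2}\,dm\leq e^{1+\kappa C}.
$$
Thus $(\rho_k)$ is uniformly integrable on $\TT$, and $|f|=1$ a.e. It follows that
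$$
1=\sum_{n\geq1}|\widehat f(n)|^2\leq\sum_{n\geq1}n\,|\widehat f(n)|^2\leq1,
$$
so $f=\lambda z$ with $|\lambda|=1$. Therefore $|f_k'(0)|\to1$, that is, $d(f_k)\to0$.
\end{proof}

\end{document}
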